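\documentclass[12pt,reqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\eps}{\epsilon}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\DD}{{\mathbb D}}
\newcommand{\so}{{\mathbb S}^1}
\newcommand{\XX}{{\mathcal X}}
\newcommand{\Dr}{{\mathcal D}}
\newcommand{\Er}{{\mathcal E}}
\newcommand{\HH}{{\bf H}}
\newcommand{\one}{{\bf 1}}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title{On a rearrangement inequality for vortices and the symmetry of minimizers in Ginzburg--Landau systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove an inequality of P\'olya--Szeg\H o type for degree-one maps from the disk, or from the plane, into the closed unit disk. The Dirichlet energy decreases when the modulus is replaced by its radially increasing rearrangement and the phase by the polar angle, and it decreases strictly unless the map is already a radial vortex. We deduce that the energy minimizing fractional vortex of the two-component Ginzburg--Landau functional is radially symmetric and unique, both in the disk and in the plane, for all values of the parameters. Symmetry of minimizing vortices also follows for cooperative systems with any number of components, for the scalar equation with nonconvex potentials, and for the easy-plane ferromagnet in a disk.
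\end{abstract}

\section{Introduction}

This paper is concerned with the symmetry of energy minimizing vortices. For a bounded domain $\Omega\subset\RR^2$ and $\Psi=(\psi_1,\dots,\psi_m)\in H^1(\Omega;\CC^m)$, let
\begin{equation}\label{E}
E(\Psi;\Omega)=\int_\Omega\Big\{\frac12|\nabla\Psi|^2+W(\Psi)\Big\}\,dx,
\qquad W(\Psi)=F(|\psi_1|^2,\dots,|\psi_m|^2).
\end{equation}
We assume throughout that $F\in C^2([0,\infty)^m)$, that $\nabla F$ grows at most polynomially, and that
$$F\ge0,\qquad F(t_1^2,\dots,t_m^2)=0,$$
for given constants $t_k\ge0$. We write $x=re^{i\theta}$, and $\DD_L$ for the disk of radius $L$ about the origin.

The core of a vortex is described by either of two problems. The first is to minimize $E(\Psi;\DD_1)$ under the condition
\begin{equation}\label{bc}
\psi_k=t_ke^{in_k\theta}\quad\text{on }\partial\DD_1,\qquad n=[n_1,\dots,n_m]\in\{0,\pm1\}^m,
\end{equation}
where we agree that $n_k=0$ if $t_k=0$. The second concerns solutions in all of $\RR^2$ of the Euler--Lagrange system
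\begin{equation}\label{eqns}
\Delta\psi_k=2\,\partial_kF(|\psi_1|^2,\dots,|\psi_m|^2)\,\psi_k,\qquad k=1,\dots,m.
\end{equation}

\begin{defn}
A bounded entire solution $\Psi$ of \eqref{eqns} with $\int_{\RR^2}W(\Psi)<\infty$ is \emph{locally minimizing} if $E(\Psi;\DD_L)\le E(\Psi+V;\DD_L)$ for all $L>0$ and all $V\in H^1_0(\DD_L;\CC^m)$.
\end{defn}

In both problems the basic question is whether minimizers are \emph{equivariant}, that is, of the form $\psi_k=f_k(r)e^{in_k\theta}$.

\medskip

Our guiding example is the two-component potential of Alama, Bronsard \& Mironescu \cite{AB,ABM1,ABM2},
\begin{equation}\label{model}
W(\psi_+,\psi_-)=\frac1{4\eps^2}\big(|\Psi|^2-1\big)^2+\frac\beta{4\eps^2}\big(|\psi_+|^2-|\psi_-|^2\big)^2,\qquad\beta,\eps>0,
\end{equation}
for which $t_\pm=1/\sqrt2$. The elementary defects of this model are the fractional vortices, with degrees $[1,0]$ or $[0,1]$. It is shown in \cite{ABM1} that locally minimizing solutions with these degrees exist and never vanish, and also that there is a unique equivariant solution. To our knowledge, it has not been known for any $\beta\ne1$ whether they are the same. We prove that they are.

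\begin{thm}\label{thm1}
Let $W$ be given by \eqref{model}, with any $\beta>0$ and $\eps>0$.
\begin{enumerate}
\item[(i)] $E(\,\cdot\,;\DD_1)$ has exactly one minimizer with boundary values $\frac1{\sqrt2}(e^{i\theta},1)$. It has the form $(f_+(r)e^{i\theta},f_-(r))$.
\item[(ii)] Up to translation and a constant phase factor in each component, there is exactly one locally minimizing solution with degrees $[1,0]$ at infinity. It is the equivariant solution.
\end{enumerate}
\end{thm}

Symmetry is delicate even for one component and the classical potential $(1-|u|^2)^2/4\eps^2$. In the plane it was proved by Mironescu \cite{M2}; see also Shafrir \cite{Sh} and Sandier \cite{Sa2}. In the disk it is Problem~10 of Bethuel, Brezis \& H\'elein \cite{BBH} and Open Problem~2.2 of Brezis \cite{Br}. Stability of the equivariant solution is due to Lieb \& Loss \cite{LL} and Mironescu \cite{M1}, and the case of small $\eps$ to Pacard \& Rivi\`ere \cite{PR}. Minimality for every $\eps$ was obtained only recently by Chen, Liu, Wei \& Yang \cite{CLWY}, and extended to all dimensions by Ignat \& Nguyen \cite{IN2}. These last two proofs use the quartic form of the potential and fine estimates on the radial profile, and in two dimensions they start from the theorem of \cite{M2}. That theorem rests on a Pohozaev identity for the quotient of the solution by the radial profile. The identity was extended in \cite{ABM2} to two components with a common zero and a common profile, but a fractional vortex has neither.

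\medskip

We take a different route, and show that vortices can be symmetrized. For $t>0$ and $n\in\ZZ$, let $\XX_n(t)$ be the set of $\psi\in H^1_{loc}(\RR^2;\CC)$ such that
\begin{gather*}
|\psi|-t\in H^1(\RR^2),\qquad |\psi|\to t\ \text{ uniformly as }|x|\to\infty,\\
\psi=|\psi|\,e^{i(n\theta+\chi)}\ \text{ outside some disk, with $\chi$ real-valued and }\nabla\chi\in L^2 .
\end{gather*}
Outside that disk we have, with $\rho=|\psi|$,
\begin{equation}\label{expand}
|\nabla\psi|^2-\frac{n^2t^2}{r^2}=|\nabla\rho|^2+t^2|\nabla\chi|^2+(\rho^2-t^2)|n\nabla\theta+\nabla\chi|^2+\frac{2nt^2}{r^2}\,\partial_\theta\chi .
\end{equation}
The last term has mean zero on circles, and the other terms on the right are integrable. Hence the renormalized Dirichlet integral
$$\Dr(\psi)=\lim_{L\to\infty}\Big[\int_{\DD_L}|\nabla\psi|^2-2\pi n^2t^2\ln L\Big]$$
exists and is finite. Denote by $y^*$ the symmetric decreasing rearrangement of a function $y\ge0$. For $u\in\XX_1(1)$ with $|u|\le1$, we set
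$$u^\#=\big(1-(1-|u|)^*\big)\,e^{i\theta}.$$
Thus $u^\#$ is the equivariant map whose modulus is nondecreasing in $r$ and equimeasurable with $|u|$. Our main result is the following.

\begin{thm}\label{thm2}
\begin{enumerate}
\item[(i)] Let $u\in\XX_1(1)$ with $|u|\le1$. Then $u^\#\in\XX_1(1)$ and
$$\Dr(u^\#)\le\Dr(u).$$
Equality holds if and only if $u=e^{i\alpha}u^\#(\,\cdot-x_0)$ for some $\alpha\in\RR$, $x_0\in\RR^2$.
\item[(ii)] Let $u\in H^1(\DD_1;\CC)$ with $|u|\le1$ and $u=e^{i\theta}$ on $\partial\DD_1$, extended by $e^{i\theta}$ to the plane. Then $u^\#=e^{i\theta}$ on $\partial\DD_1$, and
$$\int_{\DD_1}|\nabla u^\#|^2\le\int_{\DD_1}|\nabla u|^2,$$
with equality only if $u=u^\#$.
\end{enumerate}
\end{thm}

The difficulty lies in the phase. The modulus of $u$ behaves well under rearrangement, but the energy of the phase may go up, because an elongated core has larger logarithmic capacity than a round core of the same area. We show that this increase is controlled by the isoperimetric deficits of the level sets of $|u|$, and that it is always paid for by the gain in the classical P\'olya--Szeg\H o inequality for the modulus.

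No potential appears in Theorem~\ref{thm2}, and so it applies to systems and requires no convexity. We say that $F$ is \emph{cooperative for the degrees} $n$ if there are signs $\nu_k\in\{\pm1\}$ such that
\begin{equation}\label{coop}
\nu_k=1\ \text{ whenever }n_k\ne0,\qquad \nu_k\nu_l\,\partial_k\partial_lF\le0\ \text{ for all }k\ne l .
\end{equation}
When $m=1$ this is no restriction.

\begin{thm}\label{thm3}
Let $F$ be cooperative for $n\in\{0,\pm1\}^m$. Then every minimizer of $E(\,\cdot\,;\DD_1)$ with boundary condition \eqref{bc} has the form
\begin{equation}\label{equiv}
\psi_k=e^{i\alpha_k}f_k(r)e^{in_k\theta},\qquad\alpha_k\in\RR,\quad f_k\ge0,\quad\nu_kf_k\text{ nondecreasing},
\end{equation}
with $e^{i\alpha_k}=1$ when $t_k>0$. If $F$ is strictly convex, the profiles $f_k$ are unique.
\end{thm}

In the plane we also assume that the minimum of $W$ is nondegenerate: for each $M>0$ there is $c>0$ such that
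\begin{equation}\label{nondeg}
W(\Psi)\ge c\sum_k(|\psi_k|-t_k)^2\qquad\text{for }|\Psi|\le M.
\end{equation}

\begin{thm}\label{thm4}
Assume \eqref{nondeg}.
\begin{enumerate}
\item[(i)] Every locally minimizing solution has degrees $n\in\{0,\pm1\}^m$ at infinity.
\item[(ii)] Suppose that $F$ is cooperative for $n$, and that $\partial_k\partial_lF<0$ whenever $k\ne l$ and $n_kn_l\ne0$. Then every locally minimizing solution with degrees $n$ has the form \eqref{equiv} after a translation. If $F$ is strictly convex, the profiles $f_k$ are unique.
\item[(iii)] If $F$ is cooperative for $n\in\{0,\pm1\}^m$, and $c$ in \eqref{nondeg} is independent of $M$, then a locally minimizing solution with degrees $n$ exists.
\end{enumerate}
\end{thm}

For $m=1$ these theorems give new proofs of the result of \cite{CLWY} and of the symmetry of local minimizers in \cite{M2}, and extend the symmetry statements to nonconvex potentials. Unlike the method of \cite{M2}, ours says nothing about solutions which do not minimize. The hypothesis \eqref{coop} cannot be dropped. It fails for \eqref{model} with $n=[1,1]$ and $0<\beta<1$, and in that case the equivariant solution is not minimizing in the plane, nor in the disk for small $\eps$ \cite{ABM2}.

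Section~\ref{sec2} contains a geometric lower bound for the phase, which we use in Section~\ref{sec3} to prove Theorem~\ref{thm2}. The disk is treated in Section~\ref{sec4} and the plane in Section~\ref{sec5}. We close the Introduction with two families of physical models.

\subsection*{Mixtures of condensates}

A miscible mixture of Bose--Einstein condensates has the potential
$$W(\Psi)=\frac14\sum_{k,l}A_{kl}\big(|\psi_k|^2-t_k^2\big)\big(|\psi_l|^2-t_l^2\big),$$
with $A$ symmetric and positive definite, and $t_k>0$. Here $F$ is strictly convex, and \eqref{nondeg} holds with $c$ independent of $M$. Entire solutions are automatically bounded, by the Keller--Osserman estimate applied to $\Delta|\Psi|^2\ge c|\Psi|^4-C$.

When $m=2$, condition \eqref{coop} holds for $n=[1,0]$ whatever the sign of $A_{12}$, since $\nu_2$ is at our disposal. In particular, Theorem~\ref{thm1} is a special case of Theorems~\ref{thm3} and \ref{thm4}. If $A_{kl}<0$ for all $k\ne l$, we obtain a complete classification for any $m$: up to translations and constant phases there is exactly one locally minimizing solution for each $n\in\{0,\pm1\}^m$, it is equivariant, and there are no others. For $n=[1,1]$ this was proved in \cite{ABM2} for the balanced potential \eqref{model} with $\beta>1$, by reduction to the scalar equation. For general coefficients, stability and nondegeneracy of the equivariant $[1,1]$ solution were studied by Alama \& Gao \cite{AG} and Duan \& Yang \cite{DY}.

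\subsection*{Easy-plane ferromagnets}

In a ferromagnet the order parameter ${\bf m}=(u,m_3)$ takes values in ${\mathbb S}^2\subset\CC\times\RR$, and it leaves the equator in the core of a vortex.

\begin{cor}\label{meron}
Let $V:[0,1]\to\RR$ be continuous. Every minimizer of
$$\int_{\DD_1}\Big\{\frac12|\nabla{\bf m}|^2+V(m_3^2)\Big\},\qquad {\bf m}\in H^1(\DD_1;{\mathbb S}^2),\quad{\bf m}|_{\partial\DD_1}=(e^{i\theta},0),$$
has the form $\big(f(r)e^{i\theta},\pm\sqrt{1-f(r)^2}\big)$, with $f$ nondecreasing.
\end{cor}

For $V(m_3^2)=m_3^2/2\eps^2$, Hang \& Lin \cite{HL} proved that the equivariant vortex is stable. Ignat \& Nguyen \cite{IN1} treated convex potentials, showed that there are exactly two minimizers among equivariant maps, and left global minimality open. Corollary~\ref{meron} settles this question in two dimensions. Likewise Theorem~\ref{thm3}, with $t=(1,0)$ and $\nu=(1,-1)$, settles it for their extended model, whose potential is $\frac1{2\eps^2}(1-|{\bf m}|^2)^2+\frac1{2\eta^2}m_3^2$.

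\section{Growing convex sets}\label{sec2}

For $\tau>0$ and $P\ge0$, define
$$\mu_\tau(P)=\int_P^\infty\Big(1-\frac{\tau\ell}{2\pi}\Big)_+d\ell .$$
This function is continuous and nonincreasing in $P$. It measures the standard vortex $e^{i\theta}$ outside a disk of perimeter $P$:
\begin{equation}\label{radialmu}
\int_{|x|>R}\Big(\frac1{|x|}-\tau\Big)_+dx=\mu_\tau(2\pi R).
\end{equation}
We show that no vortex does better outside a core with the same perimeter. The argument is modeled on the ball construction of Jerrard \cite{J} and Sandier \cite{Sa1}, which was used to study the distribution function of the gradient by Serfaty \& Tice \cite{ST}. Covering the core by disks would lose a constant factor, so we use convex sets instead.

\begin{lem}\label{grow}
Let $K\subset\RR^2$ be a compact set bounded by finitely many disjoint smooth Jordan curves, of total length $P$. Let $v$ be a smooth $\so$-valued map on a neighborhood of $\overline{\RR^2\setminus K}$, with nonzero degree on large circles. Then
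$$\int_{\RR^2\setminus K}(|\nabla v|-\tau)_+\ge\mu_\tau(P)\qquad\text{for all }\tau>0.$$
\end{lem}

\begin{proof}
By Cauchy's formula, the perimeter of a convex body is the integral of its width over all directions in $[0,\pi)$. It follows that the convex hull of a closed curve has perimeter at most the length of the curve. It also follows that if two convex bodies intersect, the perimeter of the convex hull of their union is at most the sum of their perimeters. By merging repeatedly in this way, any finite family of convex bodies which is not disjoint can be covered by a disjoint family with fewer members and no greater total perimeter.

In particular, $K$ is covered by finitely many disjoint compact convex bodies of total perimeter at most $P$. It therefore suffices to prove that for any disjoint family of such bodies covering $K$, with union $U$ and total perimeter $p$,
\begin{equation}\label{induct}
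\int_{\RR^2\setminus U}(|\nabla v|-\tau)_+\ge\mu_\tau(p).
\end{equation}

We use induction on the number of bodies. The degrees of $v$ on their boundaries add up to the degree at infinity, so $v$ has nonzero degree on the boundary of one of them, say $C$. Let $C_\lambda=\{x:\operatorname{dist}(x,C)\le\lambda\}$, and let $T$ be the first value of $\lambda$ at which $C_\lambda$ meets another body, with $T=\infty$ if there is no other. For $0<\lambda<T$ the map $v$ has nonzero degree on $\partial C_\lambda$, so that $\int_{\partial C_\lambda}|\nabla v|\ge2\pi$. By Steiner's formula, $\partial C_\lambda$ has length at most $p+2\pi\lambda$. The coarea formula for the distance function now gives
\begin{equation}\label{layer}
\int_{C_T\setminus C}(|\nabla v|-\tau)_+\ge\int_0^T\big(2\pi-\tau(p+2\pi\lambda)\big)_+d\lambda=\mu_\tau(p)-\mu_\tau(p+2\pi T).
\end{equation}
If there is only one body, this is \eqref{induct}. Otherwise, replace $C$ by $C_T$ and merge. We obtain a disjoint family with fewer members and total perimeter at most $p+2\pi T$, whose union contains $U\cup C_T$. By the induction hypothesis, the integral over the complement of this union is at least $\mu_\tau(p+2\pi T)$. Adding \eqref{layer} yields \eqref{induct}.
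\end{proof}

We next transfer the bound to level sets of Sobolev maps. Here and in Section~\ref{sec3} we fix $u\in\XX_1(1)$ with $|u|\le1$. We write $u\times\nabla u=\operatorname{Im}(\bar u\nabla u)$, and
$$\rho=|u|,\qquad v=\frac u\rho,\qquad\sigma=\frac{|u\times\nabla u|}{\rho^2}.$$
Thus $\sigma=|\nabla v|$ where $\rho>0$. Setting $\sigma=0$ where $\rho=0$, we have
$$|\nabla u|^2=|\nabla\rho|^2+\rho^2\sigma^2\quad\text{a.e.}$$
For $0<s<1$, let $P(s)$ be the perimeter of the bounded set $\{\rho\le s\}$.

\begin{lem}\label{levels}
Suppose that $v=e^{i\theta}$ outside some disk. Then for a.e.\ $s\in(0,1)$,
\begin{equation}\label{levelbound}
\int_{\{\rho>s\}}(\sigma-\tau)_+\ge\mu_\tau(P(s))\qquad\text{for all }\tau>0 .
\end{equation}
\end{lem}

\begin{proof}
Fix $s_1<1$ and let $w=\min\{\rho,s_1\}\,v$. Then $w\in H^1_{loc}$, and $w=s_1e^{i\theta}$ near infinity. Choose a large disk $B$ and smooth maps $w_k$, equal to $s_1e^{i\theta}=w$ outside $B$, which converge to $w$ in $H^1(B)$ and a.e. Then $|w_k|\to|w|$ in $H^1(B)$. Let $P_k(s)$ be the perimeter of $\{|w_k|\le s\}$.

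Almost every $s\in(0,s_1)$ is a regular value of all the $|w_k|$ and satisfies $|\{\rho=s\}|=0$. For such $s$ the sets $\{|w_k|\le s\}$ converge in measure to $\{\rho\le s\}$, and so $\liminf P_k(s)\ge P(s)$. On the other hand, by Fatou's lemma and the coarea formula,
$$\int_0^{s_1}\liminf_kP_k(s)\,ds\le\lim_k\int_B\big|\nabla|w_k|\big|=\int_0^{s_1}P(s)\,ds .$$
Hence $\liminf P_k(s)=P(s)$ for a.e.\ such $s$. Lemma~\ref{grow}, applied to $v_k=w_k/|w_k|$, gives
$$\int_{\{|w_k|>s\}}(|\nabla v_k|-\tau)_+\ge\mu_\tau(P_k(s)).$$
The functions $|\nabla v_k|\one_{\{|w_k|>s\}}$ converge to $\sigma\one_{\{\rho>s\}}$ in $L^2(B)$, and agree with it outside $B$. Passing to the limit we obtain \eqref{levelbound} for a.e.\ $s<s_1$, and $s_1$ is arbitrary.
\end{proof}

\section{The rearrangement inequality}\label{sec3}

Write $u^\#=f(r)e^{i\theta}$; we also use $f$ for the radial function $f(|x|)$. For $0<s<1$, define the radius $R(s)$ and the isoperimetric deficit $\delta(s)$ by
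$$\pi R(s)^2=|\{\rho\le s\}|,\qquad\delta(s)=P(s)-2\pi R(s)\ge0 .$$
We have $R(s)>0$. Otherwise $v$ would belong to $H^1_{loc}(\RR^2;\so)$, and $v\times\nabla v$ would be curl-free in $\RR^2$, whereas its circulation on almost every large circle is $2\pi$.

By the classical P\'olya--Szeg\H o inequality, $1-f\in H^1(\RR^2)$. Thus $f$ is nondecreasing and locally absolutely continuous on $(0,\infty)$, with $f(0+)=0$, $f(\infty)=1$ and $\{f\le s\}=(0,R(s)]$. Note that $R(f(r))=r$ whenever $f'(r)>0$. We will use the change of variables
\begin{equation}\label{cov}
\int_0^1g(s)\,ds=\int_0^\infty g(f(r))f'(r)\,dr,\qquad g\ge0\text{ Borel}.
\end{equation}
It implies that $f'=0$ a.e.\ on the preimage of any null set.

\subsection*{The modulus}

Let $\gamma(s)=f'(R(s))$ when $0<s<1$ and this derivative exists, and $\gamma(s)=0$ otherwise. Then $\gamma(f(r))=f'(r)$ for a.e.\ $r$, and by \eqref{cov} we have $\gamma>0$ a.e.\ in $(0,1)$. We record the classical inequality together with its remainder.

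\begin{lem}\label{modulus}
We have
$$\int_{\RR^2}|\nabla\rho|^2-\int_{\RR^2}|\nabla f|^2=\int_{\RR^2}\big(|\nabla\rho|-\gamma(\rho)\big)^2+2\int_0^1\gamma(s)\delta(s)\,ds .$$
\end{lem}

\begin{proof}
By equimeasurability and \eqref{cov},
\begin{equation}\label{gam}
\int_{\RR^2}\gamma(\rho)^2=\int_{\RR^2}|\nabla f|^2=\int_0^1 2\pi R(s)\gamma(s)\,ds .
\end{equation}
By the coarea formula, $\int\gamma(\rho)|\nabla\rho|=\int_0^1\gamma(s)P(s)\,ds$. It remains to expand the square.
\end{proof}

\subsection*{The phase}

For $0<s<1$, let
$$N(s)=\lim_{L\to\infty}\Big[\int_{\DD_L\cap\{\rho>s\}}\sigma^2-2\pi\ln L\Big],$$
which is finite as in \eqref{expand}. The corresponding quantity for $u^\#$ is $-2\pi\ln R(s)$. The function $(\rho^2-\one_{\{\rho>1/2\}})\sigma^2$ is integrable on $\RR^2$, and
$$\rho^2-\one_{\{\rho>1/2\}}=\int_0^12s\,\big(\one_{\{\rho>s\}}-\one_{\{\rho>1/2\}}\big)\,ds,$$
where for each $x$ the integrand has one sign. By Fubini's theorem, $sN(s)$ is integrable on $(0,1)$ and
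\begin{equation}\label{DN}
\Dr(u)=\int_{\RR^2}|\nabla\rho|^2+\int_0^12s\,N(s)\,ds .
\end{equation}

The next estimate is the heart of the proof. Its right-hand side cancels the last term in Lemma~\ref{modulus}.

\begin{prop}\label{phase}
For $0<s_0<s_1<1$,
$$I:=\int_{s_0}^{s_1}2(s-s_0)\big[N(s)+2\pi\ln R(s)\big]\,ds\ \ge\ -2\int_0^1\gamma(s)\delta(s)\,ds .$$
\end{prop}

\begin{proof}
\emph{Step 1: we may assume that $v=e^{i\theta}$ near infinity.} Fix a smooth cutoff $0\le\eta\le1$, equal to $1$ on $\DD_1$ and to $0$ outside $\DD_2$. For large $L$, let $\bar\chi_L$ be the mean of $\chi$ on $\DD_{2L}\setminus\DD_L$, and replace $\chi$ by
$$\chi_L=\bar\chi_L+\eta(x/L)(\chi-\bar\chi_L).$$
By Poincar\'e's inequality on the annulus, $\nabla\chi_L\to\nabla\chi$ in $L^2$. The modulus is unchanged, and for all $s\le s_1$ the number $N(s)$ changes by $\int(|\nabla\chi_L|^2-|\nabla\chi|^2)=o(1)$. Multiplication by the constant $e^{-i\bar\chi_L}$ completes the reduction.

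\smallskip

\emph{Step 2: factorization of the radial current.} Let
$$H(s)=(\min\{s,s_1\}-s_0)_+,\qquad h(r)=H(f(r)),\qquad j(r)=\frac{h(r)^2}r,$$
and put $r_0=R(s_0)$, $r_1=R(s_1)$. Then $h$ vanishes on $(0,r_0]$, is positive and nondecreasing on $(r_0,\infty)$, and is constant on $[r_1,\infty)$. Set $\kappa=0$ on $(0,r_0]$ and $\kappa=(1/r-2h'/h)_+$ on $(r_0,\infty)$, and define
$$b(r)=\exp\Big(-\int_1^r\kappa\Big),\qquad a(r)=\frac{j(r)}{b(r)} .$$
Since $h'\ge0$, we have $0\le\kappa\le1/r$, with $\kappa=1/r$ for $r>r_1$. Therefore
\begin{equation}\label{bprop}
b\text{ is nonincreasing},\qquad rb(r)\text{ is nondecreasing, and constant for }r\ge r_1 .
\end{equation}
The function $a$ is locally absolutely continuous, and $a'b=j'+\kappa j=(j')_+$. Moreover,
$$j'=(h')^2-\Big(h'-\frac hr\Big)^2\le(f')^2 .$$
Hence
\begin{equation}\label{aprop}
0\le a'b\le(f')^2\ \text{ a.e.},\qquad a=0\ \text{ on }(0,r_0],\qquad a'=0\ \text{ on }(r_1,\infty).
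\end{equation}
In particular, $a$ is constant on every interval where $f$ is constant. So the function
$$A(s)=\int_{\{r:\,f(r)<s\}}a'(r)\,dr,\qquad0\le s\le1,$$
satisfies $A(f(r))=a(r)$.

\smallskip

\emph{Step 3: a pointwise inequality.} For $\xi\ge0$, let
$$\Phi(\xi)=2\int_0^\xi b(1/\tau)\,d\tau .$$
By \eqref{bprop}, $\Phi$ is convex and $\Phi(\xi)\le r_1b(r_1)\xi^2$, with equality for $\xi\le1/r_1$. Also $\Phi'$ is locally Lipschitz on $[0,\infty)$ and $\Phi'(0)=0$, so that
\begin{equation}\label{Phirep}
\Phi(\xi)=\int_0^\infty(\xi-\tau)_+\,\Phi''(\tau)\,d\tau,\qquad\Phi''\ge0 .
\end{equation}
For fixed $r>0$, using $h^2=rab$, we find
$$\frac d{d\xi}\Big[h(r)^2\xi^2-a(r)\Phi(\xi)\Big]=2a(r)\,\xi\Big[rb(r)-\frac1\xi\,b\Big(\frac1\xi\Big)\Big].$$
By \eqref{bprop} this is nonpositive for $\xi<1/r$ and nonnegative for $\xi>1/r$. Thus, when $s=f(r)$, the infimum
$$c(s)=\inf_{\xi\ge0}\big[H(s)^2\xi^2-A(s)\Phi(\xi)\big]$$
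is attained at $\xi=1/r$. It follows that $c$ is bounded and vanishes outside $(s_0,s_1)$, and that
\begin{equation}\label{pointwise}
H(\rho)^2\sigma^2\ge A(\rho)\Phi(\sigma)+c(\rho),\qquad\frac{H(f)^2}{|x|^2}=A(f)\,\Phi\Big(\frac1{|x|}\Big)+c(f).
\end{equation}

\smallskip

\emph{Step 4: integration.} Take $L$ so large that $\rho>s_1$, $f>s_1$ and $\sigma=1/|x|$ outside $\DD_L$. We have $\int c(\rho)=\int c(f)$ by equimeasurability. Since $H(\rho)^2=\int_{s_0}^{s_1}2(s-s_0)\one_{\{\rho>s\}}\,ds$, and similarly for $f$, \eqref{pointwise} gives
$$I=\int_{\DD_L}\Big[H(\rho)^2\sigma^2-\frac{H(f)^2}{|x|^2}\Big]\ge\int_{\DD_L}A(\rho)\Phi(\sigma)-\int_{\DD_L}A(f)\,\Phi\Big(\frac1{|x|}\Big).$$
Both integrals on the right are finite, because $A$ vanishes on $[0,s_0]$. Inserting \eqref{Phirep} and the definition of $A$ in each of them, we obtain
$$I\ge\int_{r_0}^{r_1}a'(r)\int_0^\infty\Phi''(\tau)\,Z(f(r),\tau)\,d\tau\,dr,$$
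where
$$Z(s,\tau)=\int_{\{\rho>s\}}(\sigma-\tau)_+-\int_{\{|x|>R(s)\}}\Big(\frac1{|x|}-\tau\Big)_+ .$$
The contributions to $Z$ from outside $\DD_L$ cancel. By Lemma~\ref{levels} and \eqref{radialmu}, for a.e.\ $s$ and all $\tau>0$,
$$Z(s,\tau)\ge\mu_\tau(P(s))-\mu_\tau(2\pi R(s))\ge-\delta(s)\,\one_{\{\tau<1/R(s)\}} .$$
For a.e.\ $r$ with $a'(r)>0$ we have $f'(r)>0$, by \eqref{aprop}. So for a.e.\ such $r$ the last bound holds at $s=f(r)$, and $R(s)=r$. As $\int_0^{1/r}\Phi''=2b(r)$, we conclude from \eqref{aprop} and \eqref{cov} that
$$I\ge-2\int_{r_0}^{r_1}a'(r)b(r)\,\delta(f(r))\,dr\ge-2\int_{r_0}^{r_1}f'(r)^2\,\delta(f(r))\,dr\ge-2\int_0^1\gamma\,\delta\,ds .$$
\end{proof}

\subsection*{Conclusion and the case of equality}

\begin{proof}[Proof of Theorem~\ref{thm2}]
Since $\pi R(s)^2(1-s)^2\le\|1-\rho\|_{L^2}^2$, the positive part of $\ln R$ is integrable on $(0,1)$. Let $s_0\downarrow0$ and $s_1\uparrow1$ in Proposition~\ref{phase}, using monotone convergence for the negative part of $\ln R$ and dominated convergence for the other terms. This gives
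\begin{equation}\label{phaselimit}
\int_0^12s\big[N(s)+2\pi\ln R(s)\big]\,ds\ge-2\int_0^1\gamma\,\delta\,ds>-\infty .
\end{equation}
In particular $\int_{\DD_1}f^2/|x|^2=4\pi\int_0^1s\,(\ln R(s))_-\,ds$ is finite, and so $u^\#\in\XX_1(1)$. Applying \eqref{DN} to $u$ and to $u^\#$, we get
\begin{equation}\label{diff}
\Dr(u)-\Dr(u^\#)=\int_{\RR^2}\big(|\nabla\rho|^2-|\nabla f|^2\big)+\int_0^12s\big[N(s)+2\pi\ln R(s)\big]\,ds .
\end{equation}
Lemma~\ref{modulus} and \eqref{phaselimit} now yield the inequality, with a remainder:
$$\Dr(u)-\Dr(u^\#)\ge\int_{\RR^2}\big(|\nabla\rho|-\gamma(\rho)\big)^2\ge0 .$$

Suppose that $\Dr(u)=\Dr(u^\#)$. Then $|\nabla\rho|=\gamma(\rho)$ a.e., so $\int|\nabla\rho|^2=\int|\nabla f|^2$ by \eqref{gam}. Lemma~\ref{modulus} then shows that $\delta=0$ a.e. Thus, for a.e.\ $s$, the set $\{\rho\le s\}$ agrees up to a null set with a disk of radius $R(s)$. Call its center $x_s$, and let $\theta_s$ be the polar angle about $x_s$.

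Outside this disk the field $v\times\nabla v$ is curl-free, and it has circulation $2\pi$ on almost every circle centered at $x_s$. The limit defining $N(s)$ is unchanged if the disks $\DD_L$ are centered at $x_s$, because the translated disk lies between $\DD_{L-|x_s|}$ and $\DD_{L+|x_s|}$. Expanding the square, we find
$$N(s)+2\pi\ln R(s)=\int_{|x-x_s|>R(s)}|v\times\nabla v-\nabla\theta_s|^2\ge0 .$$
By \eqref{diff} this vanishes for a.e.\ $s$. Hence $v=e^{i\alpha_s}(x-x_s)/|x-x_s|$ on $\{\rho>s\}$, for some constant $\alpha_s$. Any two of these expressions agree near infinity, so $x_s=x_0$ and $e^{i\alpha_s}=e^{i\alpha}$ do not depend on $s$. Therefore $u=e^{i\alpha}u^\#(\,\cdot-x_0)$. The converse holds because $\Dr$ is invariant under translations and constant phases. This proves (i).

In case (ii), the function $1-|u|$ vanishes outside $\DD_1$, and so does its rearrangement. Thus $\Dr(u)$ and $\Dr(u^\#)$ are the Dirichlet integrals over $\DD_1$. If they are equal, then $e^{i\alpha}(x-x_0)/|x-x_0|=x/|x|$ near infinity, which forces $x_0=0$ and $e^{i\alpha}=1$.
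\end{proof}

\section{Minimizers in the disk}\label{sec4}

We first symmetrize systems, in a form which serves for both the disk and the plane. Let $\XX_0(0)$ be the set of $\psi\in H^1(\RR^2;\CC)$ which tend to zero uniformly at infinity, with $\Dr(\psi)=\int|\nabla\psi|^2$. For $n\in\ZZ^m$, put
$$\XX_n=\prod_k\XX_{n_k}(t_k),\qquad\Er(\Psi)=\frac12\sum_k\Dr(\psi_k)+\int_{\RR^2}W(\Psi).$$
As a function of the moduli, $W$ is $C^2$ with a minimum at $t=(t_1,\dots,t_m)$. So for some $q\ge2$,
\begin{equation}\label{Wupper}
W(\Psi)\le C\sum_k\Big(\big||\psi_k|-t_k\big|^2+\big||\psi_k|-t_k\big|^q\Big),
\end{equation}
and $\Er$ is finite on $\XX_n$. Let $\HH_n\subset\XX_n$ consist of the maps with $\psi_k=t_ke^{in_k\theta}$ outside $\DD_1$. On $\HH_n$ we have $\Er(\Psi)=E(\Psi;\DD_1)$, so the Dirichlet problem \eqref{bc} amounts to minimizing $\Er$ over $\HH_n$.

We use the rearrangement inequality of Lorentz \cite{Lo}, in the form given by Burchard \& Hajaiej \cite[Theorem 1]{BH}. Let $G$ be continuous on $[0,\infty)^m$, with $G(0)=0$ and
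\begin{equation}\label{submod}
G(y\vee z)+G(y\wedge z)\le G(y)+G(z),
\end{equation}
where $\vee$ and $\wedge$ are the componentwise maximum and minimum. Let $y_1,\dots,y_m$ be nonnegative functions in $L^2(\RR^2)$ such that each $G(0,\dots,y_k,\dots,0)$ is integrable. Then
\begin{equation}\label{lorentz}
\int_{\RR^2}G(y_1^*,\dots,y_m^*)\le\int_{\RR^2}G(y_1,\dots,y_m).
\end{equation}
It suffices to have \eqref{submod} on a box $\prod[0,b_k]$, $b_k\le\infty$, containing the range of $y$, since one may replace $G(y)$ by $G(y\wedge b)$. On a box, \eqref{submod} holds if $\partial_k\partial_lG\le0$ for all $k\ne l$.

For the rest of this section $F$ is cooperative for $n\in\{0,\pm1\}^m$. Given $\Psi\in\XX_n$, define
$$y_k=\nu_k(t_k-|\psi_k|),\qquad G(y)=F\big((t_1-\nu_1y_1)^2,\dots,(t_m-\nu_my_m)^2\big),$$
so that $W(\Psi)=G(y)$. By \eqref{coop}, $G$ satisfies \eqref{submod} on the box where all $t_k-\nu_ky_k\ge0$. Denoting positive and negative parts by $y_k^\pm$, we define $\Psi^\#$ by
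$$\psi_k^\#=\big(t_k-\nu_k(y_k^+)^*\big)e^{in_k\theta}.$$

\begin{lem}\label{symm}
If $\Psi$ belongs to $\XX_n$ or $\HH_n$, then $\Psi^\#$ belongs to the same class, and $\Er(\Psi^\#)\le\Er(\Psi)$. In case of equality:
\begin{enumerate}
\item[(a)] $y_k\ge0$ for all $k$, and $\int G(y^*)=\int G(y)$;
\item[(b)] if $n_k\ne0$, then $\psi_k=e^{i\alpha_k}\psi_k^\#(\,\cdot-x_k)$ for some $\alpha_k\in\RR$, $x_k\in\RR^2$;
\item[(c)] if $n_k=0$, then $|\nabla\psi_k|=\big|\nabla|\psi_k|\big|$ a.e., and $\{y_k>s\}$ is a disk (possibly empty) for a.e.\ $s>0$.
\end{enumerate}
\end{lem}

\begin{proof}
Set $\tilde\psi_k=\min\{|\psi_k|,t_k\}\,\psi_k/|\psi_k|$ if $n_k\ne0$, and $\tilde\psi_k=t_k-\nu_ky_k^+$ if $n_k=0$. Then
$$|\nabla\psi_k|^2\ge|\nabla\tilde\psi_k|^2+|\nabla y_k^-|^2 .$$
Next, $\Dr(\psi_k^\#)\le\Dr(\tilde\psi_k)$. For $n_k=\pm1$ this is Theorem~\ref{thm2}, applied to $\tilde\psi_k/t_k$ or its conjugate. For $n_k=0$ it is the classical P\'olya--Szeg\H o inequality. Finally, \eqref{submod} with $z=0$, together with $G\ge0=G(0)$, gives $G(y^+)\le G(y)$. By \eqref{lorentz},
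$$\int W(\Psi^\#)\le\int G(y^+)\le\int W(\Psi).$$
Hence $\Er(\Psi^\#)\le\Er(\Psi)$.

If the energies are equal, all these inequalities are equalities. Then $\nabla y_k^-=0$, so $y_k^-=0$ and (a) holds. Statement (b) is the equality case of Theorem~\ref{thm2}. Statement (c) follows from the first inequality above, and from the fact that equality in the P\'olya--Szeg\H o inequality forces almost all superlevel sets to be disks \cite{BZ}.
\end{proof}

\begin{lem}\label{rays}
Let $\Psi$ minimize $\Er$ over $\XX_n$ or over $\HH_n$, and suppose that all the centers $x_k$ in Lemma~\ref{symm}(b) are at the origin. Then $\Psi$ has the form \eqref{equiv}. If $F$ is strictly convex, all minimizers of this form in the given class have the same profiles.
\end{lem}

\begin{proof}
Only the components with $n_k=0$ need attention. For $\omega\in[0,2\pi)$, let $\Psi^\omega$ be obtained from $\Psi$ by replacing each of these by the radial function $x\mapsto|\psi_k|(|x|e^{i\omega})$. For a.e.\ $\omega$, the map $\Psi^\omega$ lies in the same class as $\Psi$. The other components have radial moduli, so Fubini's theorem and (c) give
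$$\frac1{2\pi}\int_0^{2\pi}\Er(\Psi^\omega)\,d\omega=\Er(\Psi)-\frac12\sum_{n_k=0}\int_{\RR^2}\frac{(\partial_\theta|\psi_k|)^2}{r^2}.$$
By minimality, each $|\psi_k|$ is radial. The disks in (c) are then centered at the origin, and $y_k=y_k^*$. Since $|\psi_k|$ is monotone in $r$, the set $\{x\ne0:|\psi_k|>0\}$ is connected. On this set $\psi_k/|\psi_k|$ has zero gradient by (c), and so it is constant. This proves \eqref{equiv}.

Uniqueness follows from convexity in the densities, in the spirit of Brezis \& Oswald \cite{BO} and of \cite{ABM1}. Suppose that $(f_k)$ and $(g_k)$ are two sets of minimizing profiles, and let $h_k^2=\frac12(f_k^2+g_k^2)$. Then $(h_k)$ is admissible, and $(h_k')^2\le\frac12\big((f_k')^2+(g_k')^2\big)$. The angular part of the energy is affine in the squares of the profiles. By strict convexity of $F$, the energy of $(h_k)$ is strictly below the minimum unless $f_k=g_k$ for all $k$.
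\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm3}]
A minimizer in $\HH_n$ gives equality in Lemma~\ref{symm}. Since $\psi_k=t_ke^{in_k\theta}$ outside $\DD_1$, all the centers $x_k$ are at the origin, and Lemma~\ref{rays} applies. The boundary condition gives $e^{i\alpha_k}=1$ when $t_k>0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{meron}]
Let ${\bf m}=(u,m_3)$ be a minimizer and $u^\#=fe^{i\theta}$. As $|m_3|=\sqrt{1-|u|^2}$, we have $|m_3|^*=\sqrt{1-f^2}$. So $(u^\#,|m_3|^*)$ is admissible and has the same potential energy as ${\bf m}$. Theorem~\ref{thm2}(ii) and the P\'olya--Szeg\H o inequality force $u=u^\#$. Then $|m_3|$ is radial and nonincreasing. On the disk where it is positive, $m_3/|m_3|$ belongs to $H^1_{loc}$ and takes the values $\pm1$, so it is constant.
\end{proof}

\section{Minimizers in the plane}\label{sec5}

Throughout this section we assume \eqref{nondeg}. We first identify locally minimizing solutions with minimizers of $\Er$. The estimate of the phase follows Brezis, Merle \& Rivi\`ere \cite{BMR}, and the patching argument follows \cite{Sh,ABM2}.

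\begin{lem}\label{class}
Every locally minimizing solution belongs to $\XX_n$ for some $n\in\ZZ^m$.
\end{lem}

\begin{proof}
By elliptic regularity, $\Psi$ is of class $C^2$ and $\nabla\Psi$ is bounded. By \eqref{nondeg}, each $|\psi_k|-t_k$ lies in $L^2$; being Lipschitz, it tends to zero at infinity. Compare $\Psi$ with the map which equals the constant $t$ in $\DD_{L-1}$ and interpolates linearly in $r$ to $\Psi|_{\partial\DD_L}$. This gives
\begin{equation}\label{lineargrowth}
E(\Psi;\DD_L)\le CL\qquad\text{for }L\ge2 .
\end{equation}

If $t_k=0$, then $\psi_k$ and $\Delta\psi_k$ lie in $L^2$, and so $\psi_k\in H^1$. Suppose $t_k>0$. For $|x|\ge L_0$, with $L_0$ large, we may write $\psi_k=\rho e^{i(n_k\theta+\chi)}$ with $\frac9{10}t_k^2\le\rho^2\le\frac{11}{10}t_k^2$. By \eqref{eqns}, the field $\psi_k\times\nabla\psi_k$ is divergence-free in $\RR^2$. Hence
$$\operatorname{div}\big(\rho^2(n_k\nabla\theta+\nabla\chi)\big)=0,\qquad\int_{\partial\DD_L}\rho^2\,\partial_r\chi=0 .$$
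Multiply the first equation by $\chi$ and integrate over $U_L=\DD_L\setminus\DD_{L_0}$. With $\bar\chi$ the mean of $\chi$ on $\partial\DD_L$, we obtain
$$\int_{U_L}\rho^2|\nabla\chi|^2\le C+\int_{\partial\DD_L}\rho^2(\chi-\bar\chi)\,\partial_r\chi+n_k\int_{U_L}(t_k^2-\rho^2)\nabla\theta\cdot\nabla\chi .$$
Let $g(L)=\int_{U_L}|\nabla\chi|^2$. Wirtinger's inequality gives $\int_{\partial\DD_L}|\chi-\bar\chi|\,|\partial_r\chi|\le\frac L2g'(L)$, and therefore
$$\tfrac9{10}\,g\le\tfrac{11}{20}\,Lg'+C+C\sqrt g .$$
Absorbing the square root, we get $g\le\frac23Lg'+C_1$. This says that $L^{-3/2}(g-C_1)$ is nondecreasing. By \eqref{lineargrowth} it tends to zero, so $g\le C_1$ and $\nabla\chi\in L^2$.

The modulus satisfies
$$\Delta\rho=\rho\,|n_k\nabla\theta+\nabla\chi|^2+2\rho\,\partial_kF,\qquad|\rho\,\partial_kF|\le C\sum_l\big||\psi_l|-t_l\big| .$$
Thus $(\rho-t_k)\Delta\rho$ is integrable outside $\DD_{L_0}$. Take cutoffs $0\le\zeta\le1$ supported in $\DD_{2L}\setminus\DD_{L_0}$, equal to $1$ on $\DD_L\setminus\DD_{2L_0}$, with $|\Delta\zeta|\le C$. Then
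$$\int\zeta|\nabla\rho|^2=\frac12\int(\rho-t_k)^2\Delta\zeta-\int\zeta\,(\rho-t_k)\Delta\rho$$
is bounded independently of $L$, and so $\nabla\rho\in L^2$.
\end{proof}

\begin{lem}\label{patch}
A map $\Psi\in\XX_n$ is a locally minimizing solution if and only if it minimizes $\Er$ over $\XX_n$.
\end{lem}

\begin{proof}
The class $\XX_n$ is stable under compactly supported $H^1$ perturbations. So a minimizer of $\Er$ minimizes $E$ on every disk, and solves \eqref{eqns}. As $\nabla F$ has polynomial growth, it is continuous by elliptic regularity, and hence bounded.

Conversely, let $\Psi$ be locally minimizing and let $\hat\Psi\in\XX_n$. Denote their moduli and phases near infinity by $\rho_k,\chi_k$ and $\hat\rho_k,\hat\chi_k$. Let $\eta_L=\eta(\,\cdot\,/L)$, with $\eta$ as in the proof of Proposition~\ref{phase}. For $t_k>0$, let $c_k$ be the mean of $\chi_k-\hat\chi_k$ on $\DD_{2L}\setminus\DD_L$. On this annulus we use the modulus and phase
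$$\eta_L\hat\rho_k+(1-\eta_L)\rho_k,\qquad n_k\theta+\eta_L(\hat\chi_k+c_k)+(1-\eta_L)\chi_k .$$
For $t_k=0$ we take $c_k=0$ and use $\eta_L\hat\psi_k+(1-\eta_L)\psi_k$. This joins the map $(e^{ic_k}\hat\psi_k)_k$ in $\DD_L$ to $\Psi$ on $\partial\DD_{2L}$. By \eqref{expand}, \eqref{Wupper} and Poincar\'e's inequality, the energy in the annulus is $\Lambda\ln2+o(1)$ as $L\to\infty$, where $\Lambda=\pi\sum n_k^2t_k^2$. Therefore
$$E(\Psi;\DD_{2L})\le E(\hat\Psi;\DD_L)+\Lambda\ln2+o(1).$$
Subtracting $\Lambda\ln(2L)$ and letting $L\to\infty$, we obtain $\Er(\Psi)\le\Er(\hat\Psi)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm4}]
(i) Let $\Psi$ be locally minimizing. By Lemmas~\ref{class} and \ref{patch}, it minimizes $\Er$ over some $\XX_n$. Suppose that $n_k\ge2$ for some $k$; the case $n_k\le-2$ follows by conjugation. Replace $\psi_k$ by
$$t_k\prod_{l=1}^{n_k}U(x-Lz_l),\qquad U(x)=\frac x{\max\{1,|x|\}},$$
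where the $z_l$ are distinct points. As $L\to\infty$ the potential energy stays bounded, by \eqref{Wupper}. The renormalized Dirichlet integral of the new component is $-2\pi t_k^2n_k(n_k-1)\ln L+O(1)$. So $\Er$ is unbounded below on $\XX_n$, a contradiction.

\smallskip

(ii) Now equality holds in Lemma~\ref{symm}. By Lemma~\ref{rays}, it suffices to show that the centers $x_k$ coincide. Let $k\ne l$ with $n_kn_l\ne0$, and put $p_k(y)=t_k^2-(t_k-y_k)^2$, with $p_l$ defined likewise. The functions $y$ and $y^*$ take their values in a compact box. On this box,
$$\partial_k\partial_l\big(G+\lambda p_kp_l\big)=4(t_k-y_k)(t_l-y_l)\big(\partial_k\partial_lF+\lambda\big)\le0$$
for small $\lambda>0$, and the other mixed derivatives are those of $G$. We may thus apply \eqref{lorentz} to $G+\lambda p_kp_l$. In view of Lemma~\ref{symm}(a), this gives
\begin{equation}\label{overlap}
\int p_k(y^*)\,p_l(y^*)\le\int p_k(y)\,p_l(y).
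\end{equation}
By Lemma~\ref{symm}(b), the set $B_k(s)=\{|\psi_k|\le s\}$ is a disk centered at $x_k$, for $0<s<t_k$. The right-hand side of \eqref{overlap} equals
$$\int_0^{t_k}\!\!\int_0^{t_l}4ss'\,|B_k(s)\cap B_l(s')|\,ds'\,ds,$$
and the left-hand side is the same integral with the disks made concentric. Consequently, for a.e.\ $(s,s')$ one of the disks $B_k(s)$, $B_l(s')$ contains the other.

Restricting \eqref{eqns} to a ray from $x_k$, we see that the profile $f_k$ solves a homogeneous linear ordinary differential equation with continuous coefficients on $(0,\infty)$. It cannot vanish on an interval, and being monotone it is positive for $r>0$. Hence $B_k(s)$ shrinks to $\{x_k\}$ as $s\to0$, and likewise $B_l(s')$ shrinks to $\{x_l\}$. We conclude that $x_k=x_l$.

\smallskip

(iii) By Lemma~\ref{symm}, there is a minimizing sequence for $\Er$ in $\XX_n$ consisting of maps $\psi_k=(t_k-\nu_ky_k)e^{in_k\theta}$ with $y_k=y_k^*\in H^1(\RR^2)$. For such maps,
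$$\Er(\Psi)=\frac12\sum_k\Big[\int_{\RR^2}|\nabla y_k|^2+n_k^2\int_{\DD_1}\frac{(t_k-y_k)^2}{r^2}+n_k^2\int_{\RR^2\setminus\DD_1}\frac{y_k^2-2t_ky_k}{r^2}\Big]+\int_{\RR^2}G(y).$$
Here $G(y)\ge c|y|^2$, and $y_k\mapsto\int_{\RR^2\setminus\DD_1}y_k/r^2$ is a bounded linear functional on $L^2$. So the functions $y_k$ are bounded in $H^1$ along the sequence, and a subsequence converges weakly and a.e. All the other terms are nonnegative and lower semicontinuous. The limits $y_k$ are radial and nonincreasing, and therefore tend to zero at infinity. They define a minimizer of $\Er$ in $\XX_n$, which is a locally minimizing solution by Lemma~\ref{patch}.
\end{proof}

\end{document}
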